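\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\emptyset}{\varnothing}
\newcommand{\RRd}{\mathbb{R}^d}
\newcommand{\ZZd}{\mathbb{Z}^d}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pbn}{\mathbb{P}^\beta_n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bin}[2]{\mathbb{B}_{#1,#2}}
\newcommand{\Conf}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\leb}{\lambda^d}
\newcommand{\Camp}{\mathrm{C}}
\DeclareMathOperator{\med}{med}

\title{The Number-Rigidity threshold of the $\beta$-Circular Riesz gas}
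\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine for which exponents the $\beta$-circular Riesz gas on $\RRd$ is number-rigid. For every $d\ge1$, $\beta>0$ and $-2<s\le d$, every thermodynamic limit of the periodic Riesz gas is number-rigid if $s\le0$, and is not number-rigid if $s>0$. In the second case the law of the points in a bounded set, given the outside, is equivalent to the Poisson law. Dereudre and Vasseur had obtained this for one particular limit and $d-1<s<d$. We first establish canonical DLR equations in the whole range, including below the Coulomb exponent, and then prove the dichotomy for all their non-empty stationary solutions of finite intensity. For $0<s<d$ we also obtain grand canonical DLR equations in which the potential is renormalized by the uniform background.
\end{abstract}

{\it key words:} Riesz gas, number-rigidity, DLR equations, equivalence of ensembles.

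\section*{Introduction}

The Riesz potential of exponent $s$ on $\RRd$ is
\[
g(x)=|x|^{-s}\quad(s>0),\qquad g(x)=-\log|x|\quad(s=0),\qquad g(x)=-|x|^{-s}\quad(-2<s<0).
\]
It is not integrable at infinity when $s\le d$. This range contains the Coulomb gases ($s=d-2$) and the log-gases ($s=0$); see \cite{Lewin} for a survey. A $\beta$-circular Riesz gas is a limit, as $n\to\infty$ along a subsequence, of the Gibbs measure of $n$ particles on a torus of volume $n$. A possible effect of the long range is \emph{number-rigidity} \cite{GP,HS}: the configuration outside a bounded set determines how many points lie inside.

Dereudre and Vasseur \cite{DV} proved that for $d-1<s<d$ there \emph{exists} a $\beta$-circular Riesz gas for which, given the outside of a compact set of positive volume, every number of points has positive probability. They suggested that no solution of the canonical Dobrushin--Lanford--Ruelle (DLR) equations is number-rigid in this range, and conjectured rigidity for $s\le d-1$. Lewin \cite{Lewin} observed that in dimension two the expected decay of correlations points instead to the threshold $s=0$. Thoma \cite{Thoma} disproved the conjecture of \cite{DV} by showing that there are non number-rigid Coulomb gases in every dimension $d\ge3$, and raised the case $d-2<s\le d-1$ as an open problem. Rigidity is known for the $\mathrm{Sine}_\beta$ process \cite{CN,DHLM} and for the two-dimensional Coulomb gas \cite{GP,Leble}. In dimension one it is also known for $-2<s\le-1$, for limits of gases on intervals \cite{DD}, and for $-1<s<0$, for periodic limits, by combining \cite{DD} with the displacement bounds of Pei \cite{Pei}. Canonical DLR equations are proved in \cite{DHLM,DV,Leble,Pei} for the models studied there. To our knowledge, the rigidity question was open for all $0<s\le d-1$ with $s\neq d-2$, for $s=0$ when $d\ge3$, and for $s<0$ when $d\ge2$.

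Our main result, Theorem~\ref{T:main}, answers it for the circular gas in the whole range $-2<s\le d$. In every dimension and at every temperature, \emph{a $\beta$-circular Riesz gas is number-rigid if and only if $s\le0$}. For $s>0$ the conclusion of \cite{DV} holds for every limit. The same dichotomy holds for all non-empty stationary solutions of the canonical DLR equations with finite intensity, which confirms the suggestion of \cite{DV} for stationary processes. That circular gases solve these equations is Theorem~\ref{T:DLR}. Finally, Theorem~\ref{T:GC} identifies the compensator left undetermined in \cite{DV}: it can be taken to be the integral one, up to a translation-invariant chemical potential.

The proofs use no local law and no electric formalism. They rest on one observation. A particle can always be moved by a vector $u$, so the potential at its destination cannot be much lower than at its starting point, except for the contribution of the particle itself. This contribution is bounded in $u$ exactly when $s>0$. The one-sided bound becomes two-sided by positive definiteness in finite volume, and by stationarity in infinite volume. Several ingredients come from earlier work. Sending a point far away and averaging over its destination with the ergodic theorem is the strategy of \cite{DV}. Playing a move against the reverse move is in the spirit of the symmetrization of \cite{Thoma}. The principle that stationarity and canonical DLR equations force rigidity for potentials such as the logarithm is due to \cite[Section~3.5]{DHLM}; we give a different proof, which also covers $s\le-1$.

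Section~1 contains the definitions and the statements, and Section~2 the proofs.

\tableofcontents

\section{Model and Results}

\setcounter{subsection}{-1}
\subsection{Notations}

Throughout, $d\ge1$, $\beta>0$ and $-2<s\le d$ are fixed. Constants $C$ depend only on these parameters and on their subscripts. We write $\leb$ for the Lebesgue measure, $B_r$ for the closed centred ball of radius $r$, $\Lambda_p$ for the centred half-open cube of volume $p$, and $e_1=(1,0,\dots,0)$. The Fourier transform is $\widehat f(q)=\int f(x)e^{-iq\cdot x}dx$, and $a^-=\max(-a,0)$.

Let $\Conf$ be the space of locally finite subsets of $\RRd$. For $\gamma\in\Conf$ we put $\gamma_\Delta=\gamma\cap\Delta$, $N_\Delta(\gamma)=|\gamma_\Delta|$ and $\theta_u\gamma=\gamma-u$. The $\sigma$-algebra generated by $\gamma_\Delta$ is $\F_\Delta$, and $\Ecal_\Delta=\sigma(N_\Delta,\F_{\Delta^c})$. Measurability with respect to these $\sigma$-algebras is understood up to null sets. The Poisson process of intensity one in $\Delta$ is $\Pi_\Delta$, and $\Bin{\Delta}{k}$ is the law of $k$ independent uniform points in $\Delta$.

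A sequence of point processes converges \emph{locally} if the expectations of $f(\gamma_\Delta)$ converge whenever $\Delta$ is bounded, $f$ is measurable and $f/(1+N_\Delta)$ is bounded. The \emph{Campbell measure} of a point process $\P$ is the measure on $\RRd\times\Conf$ given by
\[
\Camp_\P(f)=\E\sum_{x\in\gamma}f(x,\gamma\setminus x).
\]
For an integrable function $\varphi$ we write $X(\varphi)=\sum_{y\in\gamma}\varphi(y)-\int\varphi$.

\subsection{Circular-Riesz interaction}

We use the classical Ewald decomposition into Gaussians. Let $G_t(x)=e^{-|x|^2/t}$ and $\nu(dt)=c_st^{-1-s/2}dt$, where $c_s=1/|\Gamma(s/2)|$ for $s\ne0$ and $c_0=1/2$. Then $g(x)-g(y)=\int_0^\infty(G_t(x)-G_t(y))\nu(dt)$ for $x,y\neq0$. For $R\ge1$ set
\[
v=\int_0^1G_t\,\nu(dt),\qquad w=\int_1^\infty(G_t-1)\,\nu(dt),\qquad k_R=\int_1^{R^2}G_t\,\nu(dt),\qquad g^{(R)}=v+k_R.
\]
Thus $g=v+w$ up to an additive constant. The short-range part $v$ is positive, has Gaussian decay, and is integrable if $s<d$. The long-range part $w$ is smooth and even, with $w\le w(0)=0$, and $k_R-k_R(0)\to w$ locally uniformly with its derivatives. The function $w$ is bounded if $s>0$, and tends to $-\infty$ at infinity if $s\le0$.

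For $n\ge1$ and $L=n^{1/d}$, define
\[
G_{t,n}=\sum_{m\in\ZZd}G_t(\cdot+Lm)-\frac{(\pi t)^{d/2}}{n},\qquad
v_n=\sum_{m\in\ZZd}v(\cdot+Lm),\qquad w_n=\int_1^\infty G_{t,n}\,\nu(dt).
\]
The periodic potential and the energy on the torus $\RRd/L\ZZd$ are
\[
g_n=v_n+w_n,\qquad H_n(x_1,\dots,x_n)=\sum_{i<j}g_n(x_i-x_j).
\]
For $s<d$ and $q\in\frac{2\pi}{L}\ZZd\setminus\{0\}$ we have
\begin{equation}\label{E:fourier}
\int_{\Lambda_n}g_n(x)e^{-iq\cdot x}dx=\int_0^\infty(\pi t)^{d/2}e^{-t|q|^2/4}\nu(dt)=c_{d,s}|q|^{s-d}=:\widehat g(q).
\end{equation}
So $g_n$ is the usual periodic Riesz potential, up to an additive constant which plays no role. For $d-1<s<d$ it is the one of \cite{DV}, both having gradient $\sum_m\nabla g(\cdot+Lm)$. For a finite configuration $\eta$ we also write $H(\eta)=\sum_{\{x,y\}\subset\eta}g(x-y)$.

\subsection{$\beta$-Circular Riesz gases}

\begin{defin}
Let $(x_1,\dots,x_n)$ have density proportional to $e^{-\beta H_n}$ on $(\RRd/L\ZZd)^n$, with expectation $\E_n$. We denote by $\Pbn$ the law of the periodic configuration $\gamma=\{x_1,\dots,x_n\}+L\ZZd$. A \emph{$\beta$-circular Riesz gas} is a local limit of a subsequence of $(\Pbn)_{n\ge1}$.
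\end{defin}

Each $\Pbn$ is stationary with intensity one. Keeping only the points in $\Lambda_n$, as in \cite{DV}, does not change the local limits.

\begin{prop}\label{P:existence}
Every subsequence of $(\Pbn)$ has a locally convergent subsequence. Every $\beta$-circular Riesz gas is stationary, has intensity one, and is almost surely non-empty.
\end{prop}

\subsection{Canonical DLR equations}

The short-range potential and the truncated long-range potential of a configuration are
\[
S(x,\gamma)=\sum_{y\in\gamma}v(x-y),\qquad U_R(x,\gamma)=\sum_{y\in\gamma}k_R(x-y)-\int k_R.
\]
In the next definition, $W(x,\gamma)$ stands for $\sum_{y\in\gamma}[w(x-y)-w(y)]$, a series which need not converge absolutely when $s\le d-1$. We often omit the argument $\gamma$.

\begin{defin}\label{D:gibbs}
Let $\P$ be a stationary point process with finite intensity and $\P(\{\emptyset\})=0$. We call $\P$ a \emph{stationary canonical Gibbs process} if there is a measurable map $\gamma\mapsto W(\cdot,\gamma)\in C^1(\RRd)$, with $W(0,\gamma)=0$, which has the following properties.
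\begin{enumerate}[label=(\alph*)]
\item For every $u$, almost surely, $W(\cdot,\theta_u\gamma)=W(\cdot+u,\gamma)-W(u,\gamma)$.
\item As $R\to\infty$, $\nabla U_R-\nabla U_R(0)\to\nabla W-\nabla W(0)$ locally uniformly, in probability.
\item For every bounded Borel set $\Delta$ with $\leb(\Delta)>0$, the function
\[
W_\Delta(x,\gamma)=W(x,\gamma)-\sum_{y\in\gamma_\Delta}[w(x-y)-w(y)]
\]
is $\Ecal_\Delta$-measurable, and the law of $\gamma_\Delta$ given $\Ecal_\Delta$ is
\begin{equation}\label{E:kernel}
\K_\Delta(d\eta)=\frac{1}{Z_\Delta(\gamma)}e^{-\beta(H(\eta)+M_\Delta(\eta,\gamma))}\,\Bin{\Delta}{N_\Delta(\gamma)}(d\eta),
\end{equation}
where $Z_\Delta$ normalizes and $M_\Delta(\eta,\gamma)=\sum_{x\in\eta}[W_\Delta(x,\gamma)+S(x,\gamma_{\Delta^c})]$.
\end{enumerate}
\end{defin}

\begin{rem}[The case $s>d-1$]\label{R:DV}
Here $\nabla w$ is integrable. Under any stationary process of finite intensity, the series $W=\sum_{y\in\gamma}[w(\cdot-y)-w(y)]$ therefore converges absolutely, and it satisfies (a) and (b). Up to a term which does not depend on the positions of the points of $\eta$, $M_\Delta$ is then the move function $\sum_{x\in\eta}\sum_{y\in\gamma_{\Delta^c}}[g(x-y)-g(y)]$ of \cite{DV}. So Definition~\ref{D:gibbs} covers all almost surely non-empty stationary solutions, with finite intensity, of the equations of \cite{DV}.
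\end{rem}

\begin{thm}\label{T:DLR}
For $-2<s\le d$, every $\beta$-circular Riesz gas is a stationary canonical Gibbs process. If $s>-1$, then moreover
\begin{equation}\label{E:explicit}
W(x,\gamma)=\lim_{R\to\infty}\sum_{y\in\gamma}[k_R(x-y)-k_R(y)]
\end{equation}
locally uniformly in $x$, in probability.
\end{thm}

\subsection{The Number-Rigidity threshold}

\begin{defin}
A point process is \emph{number-rigid} if $N_\Delta$ is $\F_{\Delta^c}$-measurable for every bounded Borel set $\Delta$.
\end{defin}

\begin{thm}\label{T:main}
Let $d\ge1$, $\beta>0$ and $-2<s\le d$. Let $\P$ be any $\beta$-circular Riesz gas or, more generally, any stationary canonical Gibbs process. Let $\Delta$ be a bounded Borel set with $\leb(\Delta)>0$.
\begin{enumerate}[label=(\roman*)]
\item If $s>0$, then $\Camp_\P$ is equivalent to $\leb\otimes\P$, and the law of $\gamma_\Delta$ given $\F_{\Delta^c}$ is almost surely equivalent to $\Pi_\Delta$. In particular, almost surely,
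\[
\P(N_\Delta=k\mid\F_{\Delta^c})>0\qquad\text{for every }k\ge0,
\]
and $\P$ is not number-rigid.
\item If $s\le0$, then $\P$ is number-rigid. The law of $\gamma_\Delta$ given $\F_{\Delta^c}$ is $\K_\Delta$, which is equivalent to $\Bin{\Delta}{N_\Delta(\gamma)}$.
\end{enumerate}
\end{thm}

The rigidity conjectured in \cite{DV} thus fails for every $s\in(0,d-1]$ and holds for every $s\in(-2,0]$. In case (ii), the outside fixes the number of points in $\Delta$ and imposes no other almost sure constraint on them.

\subsection{Grand canonical DLR equations}

For $s>0$, the function $g^{(R)}$ is a soft truncation of $g$ at distance $R$: one has $g^{(R)}(x)=g(x)\chi(|x|/R)$ with $\chi(r)=\Gamma(s/2)^{-1}\int_{r^2}^\infty e^{-t}t^{s/2-1}dt$.

\begin{thm}\label{T:GC}
Let $0<s<d$ and let $\P$ be any $\beta$-circular Riesz gas.
\begin{enumerate}[label=(\roman*)]
\item For every $x$, the following limit exists almost surely and in $L^1(\P)$:
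\[
h(x,\gamma)=\lim_{R\to\infty}\Big(\sum_{y\in\gamma}g^{(R)}(x-y)-\int g^{(R)}\Big).
\]
\item There is a translation-invariant random variable $z\in(0,\infty)$ such that $\Camp_\P$ has density $z(\gamma)e^{-\beta h(x,\gamma)}$ with respect to $\leb\otimes\P$. For every bounded Borel set $\Delta$, the law of $\gamma_\Delta$ given $\F_{\Delta^c}$ is proportional to
\[
z^{|\eta|}\exp\Big(-\beta H(\eta)-\beta\sum_{x\in\eta}h(x,\gamma_{\Delta^c})\Big)\Pi_\Delta(d\eta).
\]
\item If $s>d-1$, then $\sum_{y\in\gamma_{\Lambda_p}}g(x-y)-\int_{\Lambda_p}g(y)\,dy\to h(x,\gamma)$ in $L^1(\P)$ as $p\to\infty$.
\end{enumerate}
\end{thm}

\begin{rem}[Activity and compensator]
The activity $z$ is constant when $\P$ is ergodic. We claim neither ergodicity nor uniqueness of the limit. Item (iii) concerns exactly the integral compensator proposed in \cite{DV}. With this sharp cutoff we obtain convergence in $L^1$, hence almost sure convergence only along a subsequence.
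\end{rem}

\section{Proofs}

\subsection{Preliminary lemmas}

The growth of $w$ is measured by
\[
\ell(r)=1\quad(s>0),\qquad\ell(r)=\log(2+r)\quad(s=0),\qquad\ell(r)=(1+r)^{-s}\quad(s<0).
\]
We put $\alpha=d-s$. For the kernels $\psi$ and $\kappa$ below, $\psi_R=R^{-d}\psi(\cdot/R)$ and $\kappa_R=R^{-d}\kappa(\cdot/R)$.

\begin{lem}\label{L:kernels}
\begin{enumerate}[label=(\roman*)]
\item The function $w_n$ is smooth, has mean zero and non-negative Fourier coefficients, and
\[
0\le w_n(0)-w_n(x)\le C\ell(|x|).
\]
Moreover $w_n-w_n(0)\to w$ locally uniformly. If $s>0$, then $w_n(0)\le C$.
\item If $s<d$, there is a smooth radial function $\psi$, with $\int\psi=1$ and $|\nabla^j\psi(x)|\le C_j(1+|x|)^{-d-\alpha-j}$, such that for all $n$ and $R$
\[
\int_{R^2}^\infty G_{t,n}\,\nu(dt)=\psi_R*\Big(g_n-\frac1n\int v\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\textit{(i)} With $a=\sqrt t/L$, Poisson summation gives
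\[
G_{t,n}(x)=\pi^{d/2}a^d\sum_{m\in\ZZd\setminus\{0\}}e^{-\pi^2|am|^2}\cos(2\pi m\cdot x/L).
\]
This proves the first three assertions. The sums $a^d\sum_{m\ne0}|am|^je^{-\pi^2|am|^2}$ are bounded uniformly in $a>0$, so $|\nabla^jG_{t,n}|\le C_jt^{-j/2}$. Hence $G_{t,n}(0)\le C$ and
\[
0\le G_{t,n}(0)-G_{t,n}(x)\le C\min(1,|x|^2/t).
\]
Integrating against $\nu$ over $[1,\infty)$ gives the two bounds, since $s>-2$. As $G_{t,n}\to G_t$ locally uniformly, dominated convergence gives the limit.

\textit{(ii)} Define $\widehat\psi(q)=\Gamma(\alpha/2)^{-1}\int_{|q|^2/4}^\infty e^{-t}t^{\alpha/2-1}dt$. The identity follows by comparing Fourier coefficients, as in \eqref{E:fourier}. Away from the origin, $\widehat\psi$ is smooth and decays rapidly with all its derivatives. Near the origin it equals $1-|q|^\alpha f(q)$ with $f$ smooth. By a dyadic partition of unity, $\widehat\psi$ is therefore a Schwartz function plus $\sum_{m\ge0}2^{-m\alpha}f_m(2^mq)$, where the $f_m$ are supported in a fixed annulus and have derivatives bounded uniformly in $m$. For $M>d+\alpha+j$ we get
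\[
|\nabla^j\psi(x)|\le C_{j,M}\sum_{m\ge0}2^{-m(d+\alpha+j)}(1+2^{-m}|x|)^{-M}\le C_{j,M}(1+|x|)^{-d-\alpha-j}.\qedhere
\]
\end{proof}

The next fact is standard.

\begin{lem}\label{L:tail}
Let $\P$ be stationary, and let $Y$ be a real random variable with $Y\circ\theta_{e_1}=Y$ almost surely. Then $Y$ is $\F_{\Delta^c}$-measurable for every bounded Borel set $\Delta$.
\end{lem}

\begin{proof}
Replacing $Y$ by $\arctan Y$, we may assume that $Y$ is bounded. Given $\varepsilon>0$, choose $f$ depending on a bounded region with $\E|Y-f|\le\varepsilon$. Then $\E|Y-f\circ\theta_{je_1}|\le\varepsilon$ for all integers $j$, and $f\circ\theta_{je_1}$ is $\F_{\Delta^c}$-measurable for large $j$.
\end{proof}

We use the ergodic theorem \cite{Wiener} in the following form. If $(f(x))_{x\in\RRd}$ is a measurable stationary field with $\E|f(0)|<\infty$, then its averages over $B_R$ converge, almost surely and in $L^1$, to the conditional expectation $\bar f$ of $f(0)$ given the invariant $\sigma$-algebra. The $L^1$ convergence also holds for the dilates of any fixed box. Approximating by step functions, we get
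\begin{equation}\label{E:ergodic}
\kappa_R*f(0)\longrightarrow\bar f\int\kappa\quad\text{in }L^1,\qquad\text{for every }\kappa\in L^1(\RRd).
\end{equation}

\subsection{Existence of $\beta$-Circular Riesz gases}

Let $I(\cdot\mid\cdot)$ denote relative entropy, and put
\[
F_n=H_n+\frac n2w_n(0)=\sum_{i<j}v_n(x_i-x_j)+\frac12\sum_{i,j}w_n(x_i-x_j).
\]
Both terms on the right are non-negative.

\begin{lem}\label{L:energy}
We have $I(\Pbn|_{\Lambda_n}\mid\Bin{\Lambda_n}{n})+\beta\,\E_nF_n\le Cn$ and $\E_nN_{\Lambda_1}^2\le C$.
\end{lem}

\begin{proof}
The Gibbs measure minimizes the relative entropy plus $\beta$ times the mean of $F_n$, so it suffices to find one good trial law. Starting from $\Lambda_n$, repeatedly cut each box of integer volume $m\ge2$, across its longest side, into boxes of volumes $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$. The ratio of any two sides of a box stays at most $3$. We end with a partition of $\Lambda_n$ into boxes $Q_1,\dots,Q_n$ of volume one, with sides in $[1/3,3]$.

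If $s<d$, take the $x_i$ independent and uniform in $Q_i$. The resulting configuration has relative entropy $\log(n^n/n!)\le n$. The mean of $\sum_{i\ne j}v_n(x_i-x_j)$ is at most $n\int v$. Since $w_n$ has mean zero, the mean of $\sum_{i,j}w_n(x_i-x_j)$ equals
\[
\sum_i\iint_{Q_i^2}(w_n(0)-w_n(x-y))\,dx\,dy\le Cn.
\]

If $s=d$, take $x_i$ uniform in the box with the same centre as $Q_i$ and half its sides. The entropy is at most $Cn$. The points are $1/6$-separated, so $\sum_{i<j}v_n(x_i-x_j)\le Cn$. With $\sigma_i=\delta_{x_i}-1_{Q_i}\leb$, which has mass zero,
\[
\sum_{i,j}w_n(x_i-x_j)=\sum_{i,j}\iint w_n(x-y)\,\sigma_i(dx)\sigma_j(dy)\le C\sum_{i,j}\sup_{Q_i-Q_j}|\nabla^2w_n|\le Cn.
\]
The last step uses $\nabla^2w_n=\sum_m\nabla^2w(\cdot+Lm)$ and $|\nabla^2w(x)|\le C(1+|x|)^{-d-2}$.

Finally, $v$ is bounded below on $B_{\sqrt d}$ by a positive constant. By translation invariance, $\E_n[N_{\Lambda_1}(N_{\Lambda_1}-1)]\le\frac Cn\E_n\sum_{i\ne j}v_n(x_i-x_j)\le C$.
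\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:existence}]
By Lemma~\ref{L:energy}, $I(\Pbn|_{\Lambda_n}\mid\Pi_{\Lambda_n})\le Cn+\log(e^nn!/n^n)\le Cn$. For $p\le n$, the cube $\Lambda_n$ contains at least $2^{-d}n/p$ disjoint translates of $\Lambda_p$. Entropy relative to a product measure is superadditive, so stationarity gives $I(\Pbn|_{\Lambda_p}\mid\Pi_{\Lambda_p})\le Cp$. For each $p$ the densities are thus uniformly integrable, and they lie in a weakly compact metrizable subset of $L^1(\Pi_{\Lambda_p})$. A diagonal extraction and Kolmogorov's theorem give a limit $\P$ for bounded local functions. The bound on $\E_nN_{\Lambda_1}^2$ upgrades this to local convergence. (By metrizability, the accumulation points considered in \cite{DV} are exactly these subsequential limits.) Stationarity and the intensity pass to the limit.

Since $G_{t/2}*G_{t/2}=(\pi t/4)^{d/2}G_t$, averaging over translations gives
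\[
\E_n\big[X(G_{t/2})^2\big]=(\pi t/4)^{d/2}\,\frac1n\,\E_n\sum_{i,j}G_{t,n}(x_i-x_j).
\]
Hence $\int_1^\infty t^{-d/2}\,\E_n[X(G_{t/2})^2]\,\nu(dt)\le C$ by Lemma~\ref{L:energy}. As the intensity is one, $X(G_{t/2})$ is approximated in $L^1$ by local functions, uniformly in $n$. It therefore converges in law along the subsequence, and by Fatou's lemma the same bound holds under $\P$. On the empty configuration $X(G_{t/2})^2=(\pi t/2)^d$, while $\int_1^\infty t^{d/2}\nu(dt)=\infty$ because $s\le d$. So $\P(\{\emptyset\})=0$.
\end{proof}

\subsection{Canonical DLR equations}

\subsubsection{The potential seen from a particle}

Under $\Pbn$ we put
\[
W_n(x)=\sum_{i=1}^nw_n(x-x_i),\qquad W_{n,R}(x)=W_n(x)-U_R(x)=\sum_{i=1}^n\int_{R^2}^\infty G_{t,n}(x-x_i)\,\nu(dt).
\]
If $s<d$, the total potential is $h_n=W_n+S-\int v$, and Lemma~\ref{L:kernels}(ii) reads
\begin{equation}\label{E:convolution}
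W_{n,R}=\psi_R*h_n.
\end{equation}
The point $x_1$ is uniform and independent of $\theta_{x_1}\gamma$. By exchangeability, for $f\ge0$ and every bounded Borel set $B$ of positive volume,
\begin{equation}\label{E:palm}
\E_n\sum_{x\in\gamma_B}f(\theta_x\gamma)=\leb(B)\,\E_nf(\theta_{x_1}\gamma).
\end{equation}

\begin{lem}\label{L:particle}
If $s<d$, then for all $n\geq1$ and $u\in\RRd$,
\[
\E_n\int_{u+\Lambda_1}|h_n(x_1+y)-W_n(x_1)|\,dy\le C\ell(|u|).
\]
\end{lem}

\begin{proof}
Since $v$ is integrable and has Gaussian decay, $\int_{u+2\Lambda_1}S\le C\sum_{m\in\ZZd}e^{-|m|}N_{u+m+\Lambda_1}$. By \eqref{E:palm}, the Cauchy--Schwarz inequality and Lemma~\ref{L:energy},
\begin{equation}\label{E:short}
\E_n\int_{u+\Lambda_1}S(x_1+y)\,dy\le\E_n\Big[N_{\Lambda_1}\int_{u+2\Lambda_1}S\Big]\le C.
\end{equation}
It remains to bound $T_y=W_n(x_1+y)-W_n(x_1)$. Let
\[
D_y=H_n(x_1+y,x_2,\dots,x_n)-H_n(x_1,x_2,\dots,x_n).
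\]
A change of variables on the torus gives $\E_ne^{-\beta D_y}=1$, so $\E_nD_y^-\le1/\beta$. Since $v_n\ge0$,
\[
D_y\le T_y+w_n(0)-w_n(y)+S(x_1+y).
\]
Consequently
\begin{equation}\label{E:negative}
\E_nT_y^-\le1/\beta+C\ell(|y|)+\E_nS(x_1+y).
\end{equation}
On the other hand, write $w_n(x)=\sum_qa_q\cos(q\cdot x)$ with $a_q\ge0$. By exchangeability,
\begin{align*}
\E_nT_y&=\frac1n\E_n\sum_{i,j}[w_n(x_i-x_j+y)-w_n(x_i-x_j)]\\
&=\frac1n\sum_qa_q(\cos(q\cdot y)-1)\,\E_n\Big|\sum_je^{iq\cdot x_j}\Big|^2\le0.
\end{align*}
So $\E_n|T_y|\le2\E_nT_y^-$. We conclude by integrating \eqref{E:negative} over $u+\Lambda_1$ and using \eqref{E:short}.
\end{proof}

This lemma controls the field created at scales larger than $R$.

\begin{prop}\label{P:far}
For $-2<s\le d$, $j\in\{1,2\}$ and all $n,r,R\ge1$,
\[
\E_n\Big[1_{N_{B_r}\ge1}\sup_{B_r}|\nabla^jW_{n,R}|\Big]\le C_r\,\frac{\ell(R)}{R^j}.
\]
\end{prop}

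\begin{proof}
Let $s<d$. By \eqref{E:convolution} and $\int\nabla^j\psi_R=0$,
\[
\nabla^jW_{n,R}(x_1+x)=\int\nabla^j\psi_R(x-y)\,[h_n(x_1+y)-W_n(x_1)]\,dy.
\]
For $|x|\le2r$ the kernel is bounded by $C_rR^{-d-j}(1+|y|/R)^{-d-\alpha}$. We split the integral into unit cubes and apply Lemma~\ref{L:particle}:
\[
\E_n\sup_{x_1+B_{2r}}|\nabla^jW_{n,R}|\le C_rR^{-j}\int\frac{\ell(R|y|)}{(1+|y|)^{d+\alpha}}\,dy\le C_rR^{-j}\ell(R).
\]
Here we used $\ell(R|y|)\le C\ell(R)\ell(|y|)$ and $\alpha>\max(0,-s)$. If $x\in\gamma_{B_r}$, then $B_r\subset x+B_{2r}$, so \eqref{E:palm} gives the claim.

If $s=d$, then $\nabla^jW_{n,R}(x)=\sum_{y\in\gamma}\int_{R^2}^\infty\nabla^jG_t(x-y)\,\nu(dt)$. As the intensity is one, the expectation is at most $C_r\int_{R^2}^\infty t^{(d-j)/2}\nu(dt)\le C_rR^{-j}$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{T:DLR}}

Let $\Pbn\to\P$ along a subsequence, which we do not relabel. We first construct $W$ on a larger probability space, and then show that it is a function of $\gamma$.

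\medskip
\textit{Step 1: a joint limit.}
Apply Proposition~\ref{P:far} with $R=1$, so that $W_{n,R}=W_n$. For $r'\ge r\ge1$,
\[
\Pbn\Big(\sup_{B_r}(|\nabla W_n|+|\nabla^2W_n|)>K\Big)\le\Pbn(N_{B_{r'}}=0)+C_{r'}/K.
\]
The first term on the right converges to $\P(N_{B_{r'}}=0)$, which is small for large $r'$ by Proposition~\ref{P:existence}. So $W_n-W_n(0)$ is tight in $C^1(\RRd)$, for the topology of $C^1$ convergence on compact sets. After a further extraction, Skorokhod's theorem lets us assume that almost surely
\[
\gamma_n\to\gamma\ \text{ vaguely},\qquad W_n-W_n(0)\to W\ \text{ in }C^1(\RRd),
\]
where $\gamma_n$ has law $\Pbn$ and $\gamma$ has law $\P$. The law of $(\gamma,W)$ inherits invariance under the maps
\begin{equation}\label{E:shift}
(\gamma,W)\mapsto(\theta_u\gamma,\,W(\cdot+u)-W(u)).
\end{equation}

All these processes have intensity one. In a sum of a function with Gaussian decay over the points, the contribution of the distant points is therefore small in $L^1$, uniformly in $n$. In particular $U_R(\cdot,\gamma_n)\to U_R(\cdot,\gamma)$ in $C^1(\RRd)$, in probability. Proposition~\ref{P:far} and Fatou's lemma give
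\begin{align*}
\E\Big[1_{N_{B_r}\ge1}\sup_{B_r}|\nabla(W-U_R)-\nabla(W-U_R)(0)|\Big]&\le C_r\,\ell(R)/R^2,\\
\E\Big[1_{N_{B_r}\ge1}\sup_{B_r}|\nabla(W-U_R)|\Big]&\le C_r\,\ell(R)/R.
\end{align*}
Let $R\to\infty$ and then $r\to\infty$. The first bound gives (b), because $s>-2$. The second gives \eqref{E:explicit} when $s>-1$.

For later use, we subtract in (b) the contribution of the finitely many points of $\gamma_\Delta$. This shows that (b) implies
\begin{equation}\label{E:outside}
\nabla W_\Delta-\nabla W_\Delta(0)\quad\text{is $\F_{\Delta^c}$-measurable.}
\end{equation}

\textit{Step 2: the conditional law given the field.}
Let $\Delta=B_r$, take $n$ such that $\Delta\subset\Lambda_n$, and put $\zeta_n=\gamma_n\cap(\Lambda_n\setminus\Delta)$. By definition of $\Pbn$, the law of $\gamma_n\cap\Delta$ given $\zeta_n$ is
\[
\K_{n,\Delta}(d\eta)\propto\exp\Big(-\beta\sum_{\{x,x'\}\subset\eta}g_n(x-x')-\beta\sum_{x\in\eta}[W_{n,\Delta}(x)+S_{n,\Delta}(x)]\Big)\Bin{\Delta}{N_\Delta(\gamma_n)}(d\eta),
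\]
where $W_{n,\Delta}(x)=\sum_{y\in\zeta_n}[w_n(x-y)-w_n(y)]$ and $S_{n,\Delta}(x)=\sum_{y\in\zeta_n}v_n(x-y)$.

Almost surely $\gamma$ has no point on $\partial\Delta$. Hence $\gamma_n\cap\Delta\to\gamma_\Delta$, $\zeta_n\to\gamma_{\Delta^c}$, and $N_\Delta(\gamma_n)=N_\Delta(\gamma)$ for large $n$. By Lemma~\ref{L:kernels}(i), $g_n-w_n(0)-v\to w$ and
\[
W_{n,\Delta}=W_n-W_n(0)-\sum_{y\in\gamma_n\cap\Delta}[w_n(\cdot-y)-w_n(y)]\longrightarrow W_\Delta,
\]
both locally uniformly. Also $S_{n,\Delta}\to S(\cdot,\gamma_{\Delta^c})$ uniformly on $\Delta$, in probability. Therefore $\K_{n,\Delta}$ converges in total variation, in probability, to the kernel $\K_\Delta$ of \eqref{E:kernel}. For bounded continuous $f$ and $F$, we may then pass to the limit in
\[
\E\big[f(\gamma_n\cap\Delta)F(\zeta_n,N_\Delta(\gamma_n),W_{n,\Delta})\big]=\E\big[\K_{n,\Delta}(f)F(\zeta_n,N_\Delta(\gamma_n),W_{n,\Delta})\big].
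\]
So $\K_\Delta$ is the law of $\gamma_\Delta$ given $\sigma(\Ecal_\Delta,W_\Delta)$.

\medskip
\textit{Step 3: $W$ is a function of $\gamma$.}
By \eqref{E:outside}, the only information in $W_\Delta$ which might not be in $\Ecal_\Delta$ is the vector $\nabla W_\Delta(0)$. We show that it can be read at infinity. For a real sequence $(a_j)_{j\ge1}$ let
\[
\med(a_j)=\inf\Big\{t:\ \liminf_{J\to\infty}\tfrac1J\,|\{j\le J:a_j\le t\}|\ge\tfrac12\Big\}.
\]
This quantity commutes with the addition of a constant. It is unchanged by a shift of the index, or by the addition of a sequence tending to zero. By Birkhoff's theorem it is almost surely finite for a stationary random sequence. Define, coordinate by coordinate,
\[
\xi=\med(\nabla W(je_1))\in\RRd.
\]
Since $s>-2$, $\nabla^2w$ tends to zero at infinity. So $\nabla w(je_1-y)-\nabla w(je_1)\to0$ for each $y$, and
\[
\xi=\nabla W_\Delta(0)+\med\big(\nabla W_\Delta(je_1)-\nabla W_\Delta(0)+N_\Delta\nabla w(je_1)\big).
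\]
The last term is $\Ecal_\Delta$-measurable by \eqref{E:outside}. Hence $\sigma(\Ecal_\Delta,W_\Delta)=\sigma(\Ecal_\Delta,\xi)$.

The vector $\xi$ is unchanged by \eqref{E:shift} with $u=e_1$, so $(\theta_{e_1}\gamma,\xi)$ has the same law as $(\gamma,\xi)$. For bounded $F$, the function $\E[F(\xi)\mid\gamma]$ is then $\theta_{e_1}$-invariant, hence $\F_{\Delta^c}$-measurable by Lemma~\ref{L:tail}. Thus $\xi$ and $\gamma$ are conditionally independent given $\Ecal_\Delta$. With Step~2, this shows that $\K_\Delta$ is also the law of $\gamma_\Delta$ given $\Ecal_\Delta$ alone. In particular $\K_\Delta$ is almost surely a function of $\gamma$.

On $\{N_\Delta\ge1\}$, the pair $(\gamma,\K_\Delta)$ determines the restriction to $\Delta$ of the continuous function $W_\Delta$, because $W_\Delta(0)=0$. So two copies of $W$ which are conditionally independent given $\gamma$ agree on $B_r$ whenever $N_{B_r}\ge1$. Letting $r\to\infty$, we see that $W$ is almost surely a function of $\gamma$. Now (a) follows from the invariance under \eqref{E:shift}. Moreover $\xi$ is $\F_{\Delta^c}$-measurable by Lemma~\ref{L:tail}, so $W_\Delta$ is $\Ecal_\Delta$-measurable. This proves (c) for the balls $B_r$.

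For a Borel set $\Delta\subset B_r$, we have $\Ecal_\Delta=\sigma(\Ecal_{B_r},\gamma_{B_r\setminus\Delta})$ and $W_\Delta=W_{B_r}+\sum_{y\in\gamma_{B_r\setminus\Delta}}[w(\cdot-y)-w(y)]$. Conditioning $\K_{B_r}$ on the points in $B_r\setminus\Delta$ gives (c) for $\Delta$. \qed

\subsection{The Number-Rigidity threshold}

In this section $\P$ is an arbitrary stationary canonical Gibbs process, with intensity $i(\P)$. By Theorem~\ref{T:DLR}, it suffices to prove Theorem~\ref{T:main} for such a process.

\subsubsection{Moving one point}

On $\RRd\times\RRd\times\Conf$ consider the measure
\[
\mu(f)=\E\sum_{x\in\gamma}\int f(x,x',\gamma\setminus x)\,dx',
\]
and its image $\check\mu$ under the exchange of $x$ and $x'$. The cost of moving a point $x\in\gamma$ to $x'$ is
\[
D(x,x',\gamma)=W(x',\gamma)-W(x,\gamma)-w(x'-x)+S(x',\gamma\setminus x)-S(x,\gamma\setminus x).
\]

\begin{lem}\label{L:move}
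We have $\check\mu(dx,dx',d\zeta)=e^{-\beta D(x,x',\zeta\cup x)}\mu(dx,dx',d\zeta)$.
\end{lem}

\begin{proof}
It suffices to test against $f\ge0$ supported in $\Delta\times\Delta\times\Conf$, with $\Delta$ a ball. Condition on $\Ecal_\Delta$, with $N_\Delta=k\ge1$, and let $p$ be the symmetric probability density of $\K_\Delta$ on $\Delta^k$. By \eqref{E:kernel} and the definition of $W_\Delta$, if $\gamma_\Delta=\{x,x_2,\dots,x_k\}$ then
\[
e^{-\beta D(x,x',\gamma)}=p(x',x_2,\dots,x_k)/p(x,x_2,\dots,x_k).
\]
So the conditional contribution to each side is
\[
k\int_{\Delta^{k+1}}f(x,x',\{x_2,\dots,x_k\}\cup\gamma_{\Delta^c})\,p(x',x_2,\dots,x_k)\,dx\,dx'\,dx_2\cdots dx_k.\qedhere
\]
\end{proof}

The function $a\mapsto1-e^{-a}$ is increasing and subadditive on $[0,\infty)$, and $|x+y|^2\le2|x|^2+2|y|^2$. Hence $|w(x+y)|\le2|w(x)|+2|w(y)|$. Fix a ball $B=B_r$ and put
\[
O(\gamma)=\sup_B|W(\cdot,\gamma)|+\sup_{B_{2r}}|w|.
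\]
By (a) and $v\ge0$, for each $u$ we have almost surely, for all $x\in\gamma_B$ and $b\in B$,
\begin{equation}\label{E:cost}
D(x,u+b,\gamma)\le W(u,\gamma)+2|w(u)|+O(\gamma)+O(\theta_u\gamma)+S(b,\theta_u\gamma).
\end{equation}

\subsubsection{A key estimate}

Both parts of Theorem~\ref{T:main} follow from the next proposition.

\begin{prop}\label{P:key}
We have $\displaystyle\lim_{K\to\infty}\ \sup_{u\in\RRd}\P\big(|W(u)|>2|w(u)|+K\big)=0$.
\end{prop}

\begin{proof}
The $\check\mu$-measure of $B\times(u+B)\times\Conf$ is $i(\P)\leb(B)^2$. By Lemma~\ref{L:move} and \eqref{E:cost},
\[
\E\Big[1_{N_B\ge1}\,e^{-\beta(W(u)+2|w(u)|)}\,V_u\Big]\le i(\P)\leb(B)^2,
\]
where
\[
V_u=e^{-\beta O(\gamma)}\cdot\int_Be^{-\beta(O(\theta_u\gamma)+S(b,\theta_u\gamma))}db.
\]
Markov's inequality gives, for $\delta>0$,
\[
\P\big(W(u)<-2|w(u)|-K\big)\le\P(N_B=0)+\P(V_u<\delta)+i(\P)\leb(B)^2e^{-\beta K}/\delta.
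\]
The two factors of $V_u$ are almost surely positive, and their laws do not depend on $u$. Choosing $r$ large, then $\delta$ small, then $K$ large makes the right side small, uniformly in $u$. For the upper tail, (a) gives $W(u,\gamma)=-W(-u,\theta_u\gamma)$. So $W(u)$ has the same law as $-W(-u)$, and the bound just proved applies.
\end{proof}

\subsubsection{Proof of Theorem~\ref{T:main} for $s>0$}\label{S:positive}

Here $w$ is bounded, so the family $(W(u))_{u\in\RRd}$ is tight by Proposition~\ref{P:key}. The right side of \eqref{E:cost}, as a function of $(b,\gamma)\in B\times\Conf$, is then tight under $\leb\otimes\P$, uniformly in $u$. Since $N_B$ is integrable, for every $\varepsilon>0$ there is $K$ such that, for all $u$,
\[
\mu\big(x\in B,\ x'\in u+B,\ D(x,x',\zeta\cup x)>K\big)\le\varepsilon.
\]
With Lemma~\ref{L:move} this gives the first of the inequalities
\begin{equation}\label{E:two}
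\mu(A')\le e^{\beta K}\check\mu(A')+\varepsilon,\qquad\check\mu(A')\le e^{\beta K}\mu(A')+\varepsilon,
\end{equation}
for all $u$ and all measurable $A'\subset B\times(u+B)\times\Conf$. For the second, exchange $x$ and $x'$ and translate all three coordinates by $-u$. By stationarity this exchanges $\mu$ and $\check\mu$. It maps $A'$ into $B\times(-u+B)\times\Conf$, where the first inequality applies.

Let $A\subset B\times\Conf$ be a measurable set which depends on the configuration only through a bounded region. Take $A'=\{(x,x',\zeta):(x,\zeta)\in A,\ x'\in u+B\}$. When $|u|$ is large, removing a point of $u+B$ does not affect $A$, so
\[
\mu(A')=\leb(B)\,\Camp_\P(A),\qquad\check\mu(A')=\E\Big[N_{u+B}\int_B1_A(x,\gamma)\,dx\Big].
\]
By the ergodic theorem, the average of $N_{u+B}$ over $u\in B_R$ converges in $L^1$ to an invariant random variable $\bar N$. On the invariant event $\{\bar N=0\}$, each $N_{u+B}$ has mean zero, so $\gamma=\emptyset$. Hence $\bar N>0$ almost surely. Averaging \eqref{E:two} over $u$, we see that the finite measures $m_1=\leb(B)\Camp_\P$ and $m_2=\leb\otimes(\bar N\P)$ on $B\times\Conf$ satisfy
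\[
m_1(A)\le e^{\beta K}m_2(A)+\varepsilon,\qquad m_2(A)\le e^{\beta K}m_1(A)+\varepsilon.
\]
The constant $K$ does not depend on $A$. By the monotone class theorem, both inequalities hold for all measurable $A\subset B\times\Conf$. As $\varepsilon$ is arbitrary, $m_1$ and $m_2$ have the same null sets. As $B$ is arbitrary, $\Camp_\P$ is equivalent to $\leb\otimes\P$.

Let $\P^{(k)}$ be the restriction of $\P$ to $\{N_\Delta=k\}$. By definition of $\Camp_\P$, for $k\ge1$ and $f\ge0$,
\begin{equation}\label{E:recursion}
k\int f\,d\P^{(k)}=\int1_\Delta(x)\,1_{N_\Delta(\gamma)=k-1}\,f(\gamma\cup x)\,\Camp_\P(dx,d\gamma).
\end{equation}
Identify $\gamma$ with $(\gamma_\Delta,\gamma_{\Delta^c})$. By induction, $\P^{(k)}$ is equivalent to $\Bin{\Delta}{k}\otimes\P^{(0)}$. Summing over $k$, we find that $\P$ is equivalent to $\Pi_\Delta\otimes\P^{(0)}$. So the law of $\gamma_\Delta$ given $\gamma_{\Delta^c}$ almost surely has a positive density with respect to $\Pi_\Delta$. \qed

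\subsubsection{Proof of Theorem~\ref{T:main} for $s\le0$}

Now $w(u)\to-\infty$, and $w(u+y)/w(u)\to1$ for each $y$, as $|u|\to\infty$. We measure the total charge of the configuration by
\[
Y_u(\gamma)=\frac{W(u,\gamma)+W(-u,\gamma)}{2w(u)}.
\]
This variable has three properties as $|u|\to\infty$.

First, $\P(|Y_u|>3)\to0$, by Proposition~\ref{P:key} with $K=|w(u)|$.

Second, by (a),
\[
Y_u(\theta_{e_1}\gamma)-Y_u(\gamma)=\frac{W(e_1,\theta_u\gamma)+W(e_1,\theta_{-u}\gamma)-2W(e_1,\gamma)}{2w(u)}.
\]
The law of each term of the numerator does not depend on $u$, so this tends to zero in probability.

Third, for a bounded Borel set $\Delta$, put $Y_u^\Delta=(W_\Delta(u)+W_\Delta(-u))/(2w(u))$. This variable is $\F_{\Delta^c}$-measurable by \eqref{E:outside}, because its numerator equals $\int_0^1u\cdot(\nabla W_\Delta(tu)-\nabla W_\Delta(-tu))\,dt$. Moreover
\begin{equation}\label{E:count}
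Y_u-Y_u^\Delta=\sum_{y\in\gamma_\Delta}\frac{w(u-y)+w(u+y)-2w(y)}{2w(u)}\longrightarrow N_\Delta.
\end{equation}

By the first two properties and the Borel--Cantelli lemma, we can choose $|u_j|\to\infty$ so that, almost surely, $|Y_{u_j}|\le3$ for large $j$ and $Y_{u_j}\circ\theta_{e_1}-Y_{u_j}\to0$. A bounded sequence in $L^2$ has a subsequence whose Ces\`aro means converge in $L^2$ (the Banach--Saks theorem). We apply this to $Y_{u_j}1_{|Y_{u_j}|\le3}$. After passing to that subsequence, $\frac1J\sum_{j\le J}Y_{u_j}$ converges in probability to a finite random variable $Y$, and $Y\circ\theta_{e_1}=Y$ almost surely. By Lemma~\ref{L:tail}, $Y$ is $\F_{\Delta^c}$-measurable. By \eqref{E:count},
\[
N_\Delta=Y-\lim_{J\to\infty}\frac1J\sum_{j\le J}Y_{u_j}^\Delta,
\]
with a limit in probability. So $N_\Delta$ is $\F_{\Delta^c}$-measurable. Then $\Ecal_\Delta$ and $\F_{\Delta^c}$ agree up to null sets, and the last assertion of the theorem is (c). \qed

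\subsection{Grand canonical DLR equations}

In this section $0<s<d$, and $\P$ is a $\beta$-circular Riesz gas.

\subsubsection{Integrability of the potential}

The next bound was obtained in \cite{DV} for $s>d-1$, along a well-chosen subsequence. Inserting a particle without changing the torus, as in Widom's method \cite{Widom}, gives it for every $n$.

\begin{lem}\label{L:widom}
We have $\sup_n\E_n|h_n(0)|<\infty$.
\end{lem}

\begin{proof}
Put $\tilde g_n=g_n-\frac1n\int v$. Then $h_n(x)=\sum_{j=1}^n\tilde g_n(x-x_j)$ and $\E_nh_n(0)=0$. Let $\mathbb Q$ be the Gibbs measure of $n+1$ points $x_0,\dots,x_n$ on the same torus, with pair potential $\tilde g_n$. By translation invariance, $\E_ne^{-\beta h_n(0)}$ is the ratio of the partition functions with $n+1$ and $n$ points, for the normalized Lebesgue measure. Its inverse is $\E_{\mathbb Q}e^{\beta h_n(x_0)}$. By exchangeability and Lemma~\ref{L:kernels}(i),
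\[
\E_{\mathbb Q}h_n(x_0)=\frac1{n+1}\E_{\mathbb Q}\sum_{i\ne j}\tilde g_n(x_i-x_j)\ge-w_n(0)-\int v\ge-C.
\]
Jensen's inequality gives $\E_ne^{-\beta h_n(0)}\le e^{\beta C}$. Hence $\E_n|h_n(0)|=2\E_nh_n(0)^-\le2e^{\beta C}/\beta$.
\end{proof}

Since $\E_nS(0)=\int v$, the sequence $W_n(0)$ is also bounded in $L^1$. In Step~1 of the proof of Theorem~\ref{T:DLR}, we may therefore assume in addition that $W_n(0)$ converges almost surely, to a limit $a$. Put
\[
\tilde h=a+W+S-\int v.
\]
This field is jointly stationary with $\gamma$, and $\E|\tilde h(0)|<\infty$ by Fatou's lemma. In probability, $h_n(0)\to\tilde h(0)$ and $h_n\to\tilde h$ in $L^1_{\mathrm{loc}}(\RRd)$. It follows that
\begin{equation}\label{E:limit}
\kappa*h_n(0)\longrightarrow\kappa*\tilde h(0)\quad\text{in probability},\qquad\text{for every }\kappa\in L^1(\RRd).
\end{equation}
Indeed, this is clear for bounded $\kappa$ with compact support. It extends by density, since $\E|\kappa*h_n(0)|$ and $\E|\kappa*\tilde h(0)|$ are at most $C\|\kappa\|_1$.

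\subsubsection{Proof of Theorem~\ref{T:GC}}

\textit{(i)} By \eqref{E:convolution}, $X(g^{(R)})=h_n(0)-\psi_R*h_n(0)$ under $\Pbn$. By \eqref{E:limit}, we get in the limit
\[
X(g^{(R)})=\tilde h(0)-\psi_R*\tilde h(0).
\]
Both sides are continuous in $R$, so almost surely this holds for all $R\ge1$. Let $A_r$ be the average of $\tilde h$ over $B_r$, and let $\bar h$ be its limit as $r\to\infty$. By \eqref{E:ergodic}, $\psi_R*\tilde h(0)\to\bar h$ in $L^1$. Writing $\psi'$ for the radial derivative, we also have
\[
\psi_R*\tilde h(0)=-\int_0^\infty\psi'(r)\leb(B_r)A_{rR}\,dr,\qquad\int_0^\infty|\psi'(r)|(1+r^d)\,dr<\infty.
\]
The range $r\le1/R$ contributes at most $CR^{-d}\int_{B_1}|\tilde h|$. On the remaining range dominated convergence applies, since $\sup_{r\ge1}|A_r|<\infty$. So the convergence is also almost sure. By stationarity, the limit in (i) exists for every $x$ and equals $\tilde h(x)-\bar h$. In particular
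\begin{equation}\label{E:increments}
h(x',\gamma)-h(x,\gamma)=W(x',\gamma)-W(x,\gamma)+S(x',\gamma)-S(x,\gamma).
\end{equation}

\textit{(ii)} By Theorem~\ref{T:main}, $\Camp_\P$ has a positive finite density $\rho$ with respect to $\leb\otimes\P$. Lemma~\ref{L:move} then reads
\[
\rho(x',\zeta)=e^{-\beta D(x,x',\zeta\cup x)}\rho(x,\zeta)\qquad\text{for almost every }(x,x',\zeta).
\]
Along a sequence of values of $R$, the convergence \eqref{E:explicit} holds on a set of full $\P$-measure. As $\Camp_\P$ and $\leb\otimes\P$ are equivalent, this set contains both $\zeta$ and $\zeta\cup x$ for almost every $(x,\zeta)$. Hence $W(\cdot,\zeta\cup x)=W(\cdot,\zeta)+w(\cdot-x)-w(x)$, and by \eqref{E:increments}
\[
D(x,x',\zeta\cup x)=h(x',\zeta)-h(x,\zeta).
\]
So $\rho(x,\zeta)e^{\beta h(x,\zeta)}$ is almost everywhere equal to a function $z(\zeta)\in(0,\infty)$. Both $\rho$ and $h$ are invariant under joint translations of $(x,\zeta)$, so $z$ is translation invariant. By Lemma~\ref{L:tail}, it is $\F_{\Delta^c}$-measurable.

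We may assume $\leb(\Delta)>0$. By Section~\ref{S:positive}, $\P$ is equivalent to $\Pi_\Delta\otimes\P^{(0)}$, so almost sure identities remain valid when the points in $\Delta$ are resampled. By its definition, $h(x,\zeta\cup y)=h(x,\zeta)+g(x-y)$. Iterating \eqref{E:recursion} gives, with $\eta=\{x_1,\dots,x_k\}$,
\[
\int f\,d\P^{(k)}=\int\frac{z(\zeta)^k}{k!}\int_{\Delta^k}f(\eta\cup\zeta)\,e^{-\beta H(\eta)-\beta\sum_ih(x_i,\zeta)}\,dx_1\cdots dx_k\,\P^{(0)}(d\zeta).
\]
Summing over $k$ gives the stated conditional law. Taking $f=1$ shows that its normalizing constant is almost surely finite.

\medskip
\textit{(iii)} Here $0<\alpha<1$. Let $\varphi=g1_{\Lambda_1}-v=(g-v)1_{\Lambda_1}-v1_{\Lambda_1^c}$. Since $g-v$ is smooth, $\varphi$ is integrable and of bounded variation, so $\|\varphi-\varphi(\cdot+y)\|_1\le C\min(1,|y|)$. Therefore
\[
\kappa=c\int_{\RRd}\frac{\varphi-\varphi(\cdot+y)}{|y|^{d+\alpha}}\,dy
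\]
belongs to $L^1(\RRd)$ and has integral zero. Its Fourier transform is a constant multiple of $|q|^\alpha\widehat\varphi(q)$, and we choose $c$ so that $\widehat\kappa\,\widehat g=\widehat\varphi$.

Let $R=p^{1/d}$. By homogeneity $g1_{\Lambda_p}-g^{(R)}=R^{-s}\varphi(\cdot/R)$, and this function has Fourier transform $\widehat\kappa(Rq)\widehat g(q)$. Comparing Fourier coefficients on the torus and using stationarity, we get $X(g1_{\Lambda_p}-g^{(R)})=\kappa_R*h_n(0)$ almost surely under $\Pbn$. By \eqref{E:limit} and \eqref{E:ergodic}, under $\P$,
\[
X(g1_{\Lambda_p})-X(g^{(R)})=\kappa_R*\tilde h(0)\longrightarrow0\quad\text{in }L^1.
\]
With (i), this proves (iii) for $x=0$. For general $x$, the function $g(x-\cdot)-g$ is integrable because $s>d-1$, and it is the limit in $L^1(\RRd)$ of $g^{(R)}(x-\cdot)-g^{(R)}$. Hence
\[
\sum_{y\in\gamma_{\Lambda_p}}[g(x-y)-g(y)]\longrightarrow\sum_{y\in\gamma}[g(x-y)-g(y)]=h(x,\gamma)-h(0,\gamma)\quad\text{in }L^1(\P),
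\]
which completes the proof. \qed

\end{document}
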